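\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Lacunary maximal operators of convex bodies]
{Exponential sums and sharp endpoint bounds for lacunary maximal
operators of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the weak type $(1,1)$ constant of the lacunary
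maximal operator of a symmetric convex body can grow with the
dimension. In each dimension $n\geq2$ we find a body, within a factor
$1+n^{-1/2}$ of a Euclidean ball, for which this constant is at least
$c\log n$. More generally, for any set of radii $\cR$ whose consecutive
ratios are at least $1+n^{-1/300}$, the largest possible constant is
comparable to $\sup_{r>0}\#(\cR\cap[r,nr])$.

Consequently, the logarithmic bound proved by Men\'arguez and Soria in
1992 is optimal for normed spaces, and the dimension-free lacunary
$L^p$ estimates of Bourgain and Carbery have no weak type analogue at
$p=1$. Optimality was known for general metric measure spaces, by work
of Naor and Tao.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a symmetric convex body, that is, a compact convex
set with nonempty interior and $K=-K$. Given a nonempty set of radii
$\cR\subseteq(0,\infty)$, put
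$$
 M_{K,\cR}f(x):=\sup_{r\in\cR}\frac1{|K|}\int_K|f(x-ry)|\,dy.
$$
The choice $\cR=(0,\infty)$ gives the centered Hardy--Littlewood
operator of the norm with unit ball $K$. The choice
$\cR=2^{\Z}:=\{2^k:k\in\Z\}$ gives the \emph{lacunary maximal operator}
of $K$. The dependence of these operators on $n$ has been studied since
the work of Stein and Str\"omberg \cite{SS}; a detailed account is given
by Deleaval, Gu\'edon and Maurey \cite{DGM}.

We are concerned with the smallest constant $\Theta(K,\cR)$ for which
$$
 |\{x\in\R^n:M_{K,\cR}f(x)>\lambda\}|
 \leq\frac{\Theta(K,\cR)}{\lambda}\|f\|_{L^1(\R^n)},
 \qquad f\in L^1(\R^n),\quad\lambda>0.
$$
It does not change when $K$ is replaced by an invertible linear image.
Set
$$
 \Theta_n(\cR):=\sup_{K}\Theta(K,\cR),
 \qquad
 N_n(\cR):=\sup_{r>0}\#\bigl(\cR\cap[r,nr]\bigr),
$$
where $K$ ranges over all symmetric convex bodies in $\R^n$. We write
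$B$ for the Euclidean unit ball.

Our theorem identifies the order of $\Theta_n(\cR)$ whenever the radii
are not too close together.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let
$n\geq2$, and let $\cR\subset(0,\infty)$ be a nonempty set such that
\begin{equation}\label{eq:sep}
 r'/r\geq1+n^{-1/300}\qquad\text{for all }r<r'\text{ in }\cR.
\end{equation}
Then
\begin{equation}\label{eq:main}
 cN_n(\cR)\leq\Theta_n(\cR)\leq CN_n(\cR),
\end{equation}
and $\Theta(K,\cR)\geq cN_n(\cR)$ for a symmetric convex body $K$ with
$B\subseteq K\subseteq(1+n^{-1/2})B$. In particular,
$\Theta_n(2^{\Z})$ is comparable to $\log n$.
\end{thm}

For $p>1$ the lacunary operator is well understood. Bourgain \cite{B1}
proved that, after a linear change of variables, the uniform probability
measure on $K$ has Fourier transform $O(|\xi|^{-1})$, with a constant
independent of $K$ and $n$. From such estimates, Bourgain \cite{B2} and
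Carbery \cite{Ca} obtained $L^p$ bounds for $M_{K,2^{\Z}}$ that depend
only on $p$, for all $p>1$.

At $p=1$, Stein and Str\"omberg \cite{SS} proved
$\Theta_n((0,\infty))\leq Cn\log n$, and Men\'arguez and Soria \cite{MS}
proved $\Theta_n(2^{\Z})\leq C\log n$. Naor and Tao \cite{NT} derived both
bounds from a localization theorem for metric measure spaces, which also
gives the upper bound in \eqref{eq:main}. They showed that both bounds
are sharp for certain Ahlfors--David $n$-regular abelian groups. These
groups are not normed spaces, so the possibility remained that convexity
leads to better estimates. For the full operator of the Euclidean ball a
better estimate does hold: Spector and Stockdale \cite{SpSt} recently
lowered the bound $O(n)$ of \cite{SS} to $O(\sqrt n\log n)$. For the full
operator of the cube, Aldaz \cite{Al} proved that the constants are
unbounded. Aubrun \cite{Au} then obtained the lower bound
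$(\log n)^{1-o(1)}$, and Iakovlev and Str\"omberg \cite{IS} obtained
$cn^{1/4}$. These arguments choose the radii to fit a lattice, and they
do not treat a prescribed set of radii.

This leaves two questions about the lacunary operator. Does the theorem
of Bourgain and Carbery extend to a dimension-free weak type $(1,1)$
bound? If not, is the bound of Men\'arguez and Soria attained by a norm?
We know of no earlier lower bound for $\Theta_n(2^{\Z})$ that tends to
infinity. Theorem~\ref{thm:main} answers the first question negatively
and the second positively. It also gives the order of growth for every
lacunary sequence of radii, since such a sequence satisfies
\eqref{eq:sep} once $n$ is large.

\begin{rem}
We have made no effort to optimize the exponent $1/300$. The full
operator corresponds to radii with ratio $1+1/n$, which our method does
not reach. Thus we do not decide whether $\Theta_n((0,\infty))$ has order
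$n\log n$.
\end{rem}

The idea behind the proof comes from Zhou \cite{Z}, who showed that
polynomial Fourier decay of a measure does not imply weak type $(1,1)$
for its lacunary maximal operator; see also Cen, Hong and Wu \cite{CHW}.
The measures in \cite{Z} are thickened random samples of a smooth
measure. Cancellation in exponential sums hides their fine structure from
the Fourier hypothesis. That fine structure nevertheless lets one test
function produce the same height, on disjoint sets, at logarithmically
many scales.

We hide a fine structure from the much stronger hypothesis of
log-concavity. The sample points become the coordinates of a Gaussian
vector $x\in\R^m$, and we confine their exponential sum
$m^{-1/2}\sum_je^{2\pi ix_j}$ to a narrow sector. This restricts $x$ to a
small periodic set. On the other hand, the Hessian of the sum is only
$O(m^{-1/2})$, so a soft version of the restriction preserves
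log-concavity (Lemma~\ref{lem:convex}). We then find a test measure that
responds to a single radius (Proposition~\ref{prop:switch}), and take
products to obtain equal heights on disjoint sets. Some other ingredients
also have precedents. Periodic test measures and the central limit theorem
were used for the cube in \cite{Al,Au}, and sets cut out by a normalized
sum of characters go back to Ruzsa's niveau sets \cite{Ru}. Approximating
a log-concave measure by a marginal of a convex body is a standard device.

Section~\ref{sec:blocks} introduces the basic log-concave measure and
computes its dilates modulo the integer lattice. Section~\ref{sec:proof}
builds the test measure and the convex body, and deduces
Theorem~\ref{thm:main}. Two further consequences are recorded in
Remark~\ref{rem:final}.

All implied constants in $\lesssim$ and $O(\cdot)$, and all constants
called $C$, are absolute. We put $e(\theta):=e^{2\pi i\theta}$ and
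$\TT:=\R/\Z$. Tori carry their Haar probability measure, $\one_E$ is the
indicator of $E$, and $\|\cdot\|_1$ is the $L^1$ norm or the total
variation norm. For a finite measure $\mu$ on $\R^d$ and $t>0$, we denote
by $[\mu]_t$ its image on $\TT^d$ under $x\mapsto tx\bmod\Z^d$. This
operation respects products and does not increase total variation.
Absolutely continuous measures are identified with their densities. The
letter $\Gamma$ stands for a complex Gaussian variable with density
$\pi^{-1}e^{-|w|^2}$.

\section{Construction of the log-concave measure}\label{sec:blocks}

\subsection{Sums of independent points}

We need the following form of Lindeberg's central limit theorem.

\begin{lem}\label{lem:clt}
Let $\xi_1,\ldots,\xi_m$ be independent complex random variables with
$|\xi_j|\leq1$, and put
$$
 w_0:=\frac1{\sqrt m}\sum_{j=1}^m\E\xi_j,\qquad
 a:=\frac1m\sum_{j=1}^m\E|\xi_j-\E\xi_j|^2,\qquad
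 b:=\frac1m\sum_{j=1}^m\E(\xi_j-\E\xi_j)^2.
$$
For every $a_0\geq0$ and every $1$-Lipschitz function $F:\C\to\R$,
$$
 \Bigl|\E F\Bigl(\frac1{\sqrt m}\sum_{j=1}^m\xi_j\Bigr)
       -\E F\bigl(w_0+\sqrt{a_0}\,\Gamma\bigr)\Bigr|
 \lesssim m^{-1/6}+|a-a_0|^{1/2}+|b|^{1/2}.
$$
\end{lem}

\begin{proof}
Identify $\C$ with $\R^2$, and let $F_\varepsilon$ be a mollification of
$F$ at scale $\varepsilon:=m^{-1/6}$. Then
$|F-F_\varepsilon|\leq\varepsilon$, and the third derivatives of
$F_\varepsilon$ are $O(\varepsilon^{-2})$. Replace the $\xi_j$, one at a
time, by independent Gaussian vectors with the same means and
covariances. By Taylor's formula, each replacement changes the
expectation of $F_\varepsilon$ by $O(\varepsilon^{-2}m^{-3/2})$. The
expectation of $F$ therefore changes in total by
$O(\varepsilon+\varepsilon^{-2}m^{-1/2})=O(m^{-1/6})$.

The new sum has the law of $w_0+\Sigma^{1/2}Y$, where $Y$ is a standard
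Gaussian vector in $\R^2$ and $\Sigma$ has eigenvalues $(a\pm|b|)/2$.
Also, $\sqrt{a_0}\,\Gamma$ has the law of $\sqrt{a_0/2}\,Y$. The lemma now
follows from
$\|\Sigma^{1/2}-\sqrt{a_0/2}\,I\|\leq(|a-a_0|+|b|)^{1/2}$.
\end{proof}

\subsection{The convexity estimate}

From now on $T$ is an integer larger than a suitable absolute constant,
and
\begin{equation}\label{eq:param}
 \sigma:=T^2,\qquad\delta:=T^{-5},\qquad m:=T^{120}.
\end{equation}
Note that $\delta^{-3}m^{-1/6}=\delta$. Consider the exponential sum and
the sector
$$
 G(x):=\frac1{\sqrt m}\sum_{j=1}^me(x_j),\qquad
 S:=\{\rho e(\theta):\rho\geq0,\ |\theta|\leq\delta/2\}.
$$
We regard $G$ as a function on either $\R^m$ or $\TT^m$. On $\C$ define
$$
 \psi_0:=\delta^{-1}\one_S,\qquad
 \psi(w):=\delta^{-1}\exp\bigl(-\delta^{-2}\dist(w,S)\bigr).
$$
The function $\psi$ is bounded by $\delta^{-1}$ and is
$\delta^{-3}$-Lipschitz. Moreover,
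\begin{equation}\label{eq:psi}
 \E\psi_0(\Gamma)=1,\qquad \E|\psi(\Gamma)-\psi_0(\Gamma)|\leq4\delta.
\end{equation}
To verify the inequality, note that $\partial S$ lies in the union of two
lines through the origin. The signed distance from $\Gamma$ to either
line has density at most one. The expectation is thus at most
$2\delta^{-1}\int_\R e^{-|u|/\delta^2}\,du=4\delta$.

Let $\gamma$ be the density of the centered normal law on $\R$ with
variance $\sigma^2$. Our basic measure on $\R^m$ is
\begin{equation}\label{eq:nu}
 d\nu(x):=\psi(G(x))\prod_{j=1}^m\gamma(x_j)\,dx
 =\delta^{-1}(2\pi\sigma^2)^{-m/2}e^{-U(x)}\,dx,
\end{equation}
where
$$
 U(x):=\frac{|x|^2}{2\sigma^2}+\delta^{-2}\dist(G(x),S).
$$
We do not normalize $\nu$; its mass will turn out to be close to one.

\begin{lem}\label{lem:convex}
The function $U$ is even and convex, and
\begin{equation}\label{eq:U}
 \frac{|x|^2}{2\sigma^2}\leq U(x)\leq\frac{|x|^2}{2\sigma^2}+m.
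\end{equation}
\end{lem}

\begin{proof}
We have $G(-x)=\overline{G(x)}$, and $S$ is invariant under conjugation.
Hence $U$ is even. Since $0\in S$, we have
$\delta^{-2}\dist(G(x),S)\leq\delta^{-2}\sqrt m\leq m$, which gives
\eqref{eq:U}.

The sector $S$ is convex, so $\dist(\cdot,S)$ is convex and
$1$-Lipschitz. It is therefore a supremum of affine functions
$w\mapsto\re(\zeta w)+\alpha$ with $|\zeta|\leq1$. For each such $\zeta$,
the Hessian of $\delta^{-2}\re(\zeta G(x))$ is diagonal, with entries of
absolute value at most
$$
 4\pi^2\delta^{-2}m^{-1/2}=4\pi^2T^{-50}\leq\sigma^{-2}.
$$
Adding $|x|^2/(2\sigma^2)$ produces a convex function. Thus $U$ is a
supremum of convex functions.
\end{proof}

\subsection{Dilates modulo the lattice}

For $0\leq\beta\leq1$, let
$$
 P_\beta F(w):=\E F\bigl(\beta w+\sqrt{1-\beta^2}\,\Gamma\bigr).
$$
This operator fixes constants, commutes with rotations of $\C$, and does
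not increase Lipschitz constants. It also satisfies
$\E|P_\beta F(\Gamma)|\leq\E|F(\Gamma)|$.

\begin{lem}\label{lem:dilates}
Let $T^{-1}\leq t\leq T$, let $k$ be an integer nearest to $1/t$, and put
$\beta:=\exp(-2\pi^2\sigma^2(1-kt)^2)$. Then
\begin{equation}\label{eq:dilates}
 \int_{\TT^m}\bigl|[\nu]_t(z)-P_\beta\psi(G(kz))\bigr|\,dz\lesssim\delta.
\end{equation}
\end{lem}

\begin{proof}
For $l=0,1,2$, let $g_l$ be the density of the image of
$e(lx)\gamma(x)\,dx$ under $x\mapsto tx\bmod1$. Computing its Fourier
coefficients, we find
$$
 g_l(u)=\sum_{h\in\Z}\exp\bigl(-2\pi^2\sigma^2(l-ht)^2\bigr)e(hu).
$$
Let $k_l$ be an integer nearest to $l/t$, with $k_1=k$, and let $\beta_l$
be the coefficient of $e(k_lu)$. Thus $\beta_1=\beta$. If $h\neq k_l$,
then $\sigma|l-ht|\geq\sigma t|h-k_l|/2\geq T|h-k_l|/2$. It follows that
\begin{equation}\label{eq:gl}
 g_0(u)=1+O(e^{-T}),\qquad
 g_l(u)=\beta_le(k_lu)+O(e^{-T})\quad(l=1,2).
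\end{equation}

Let $X\in\R^m$ have independent coordinates with density $\gamma$, and
write $\E_z$ for expectation conditioned on $tX\equiv z\bmod\Z^m$. By
\eqref{eq:nu} and \eqref{eq:gl},
\begin{equation}\label{eq:cond}
 [\nu]_t(z)=\prod_{j=1}^mg_0(z_j)\cdot\E_z\psi(G(X))
 =\E_z\psi(G(X))+O(\delta^{-1}me^{-T}).
\end{equation}
Under this conditioning the variables $\xi_j:=e(X_j)$ remain independent,
and $\E_z\xi_j^l=g_l(z_j)/g_0(z_j)$. The quantities in
Lemma~\ref{lem:clt} are therefore
\begin{align*}
 w_0(z)&=\beta G(kz)+O(\sqrt m\,e^{-T}),\\
 a(z)&=1-\beta^2+O(e^{-T}),\\
 b(z)&=\frac{\beta_2}m\sum_{j=1}^me(k_2z_j)
       -\frac{\beta_1^2}m\sum_{j=1}^me(2k_1z_j)+O(e^{-T}).
\end{align*}
Each of the two main terms of $b$ has $L^2(\TT^m)$ norm at most
$m^{-1/2}$. This follows from orthogonality if the relevant $k_l$ is
nonzero, and from $\beta_l\leq e^{-2\pi^2\sigma^2}$ if it is zero. Hence
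$\int|b(z)|^{1/2}\,dz\lesssim m^{-1/4}$.

Apply Lemma~\ref{lem:clt} with $F=\delta^3\psi$ and $a_0=1-\beta^2$, and
integrate in $z$. We obtain
\begin{align*}
 \int_{\TT^m}\bigl|\E_z\psi(G(X))-P_\beta\psi(G(kz))\bigr|\,dz
 &\lesssim\delta^{-3}
   \bigl(m^{-1/6}+e^{-T/2}+m^{-1/4}+\sqrt m\,e^{-T}\bigr)\\
 &\lesssim\delta.
\end{align*}
In view of \eqref{eq:cond}, this gives \eqref{eq:dilates}.
\end{proof}

If $t=1/k$ with $1\leq k\leq T$, then $\beta=1$, and $[\nu]_t$ is close
to $\psi(G(kz))$. So the height $\delta^{-1}$ persists through about
$\log_2T$ dyadic scales, as in \cite[Proposition~3.1]{Z}. To deal with
arbitrary radii, we next choose a test measure that keeps $k=1$ and
suppresses every $k\geq2$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We shall use the following inequality for functions on product spaces. If
$\|b_i\|_1\leq1$ for all $i$, then expanding
$\bigotimes_i(b_i+(a_i-b_i))$ gives
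\begin{equation}\label{eq:tensor}
 \Bigl\|\bigotimes_ia_i-\bigotimes_ib_i\Bigr\|_1
 \leq\exp\Bigl(\sum_i\|a_i-b_i\|_1\Bigr)-1.
\end{equation}

\subsection{A test measure that detects one radius}

\begin{prop}\label{prop:switch}
There are a probability measure $\omega$ on $\TT^{mT}$ and a set
$H\subset\TT^{mT}$ with $|H|=1/2$ such that
\begin{equation}\label{eq:on}
 \bigl\|\omega*[\nu^{\otimes T}]_1-2\cdot\one_H\bigr\|_1\lesssim T^{-4},
\end{equation}
whereas
\begin{equation}\label{eq:off}
 \bigl\|\omega*[\nu^{\otimes T}]_t-1\bigr\|_1\lesssim T^{-4}
\end{equation}
for every $t$ in the set
$I:=\{t\in[T^{-1},T]:|t-1|\geq1/(2T)\}$.
\end{prop}

\begin{proof}
The argument has three steps.

\smallskip
\noindent\textbf{Step 1: Definition of $\omega$.}
Let $\chi(\theta):=\sgn\cos(2\pi\theta)$ and
$\mathbf v:=(1,\ldots,1)\in\Z^m$. Let $\omega_0$ and $\omega_1$ be the
images of $d\theta$ and $\chi(\theta)\,d\theta$ under the map
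$\TT\ni\theta\mapsto\theta\mathbf v\in\TT^m$. Both have total variation
one, and their total masses are $1$ and $0$. Put
$$
 \omega:=\omega_0^{\otimes T}+\omega_1^{\otimes T}.
$$
This is an image of the measure
$(1+\chi(\theta_1)\cdots\chi(\theta_T))\,d\theta_1\cdots d\theta_T$, so it
is a probability measure.

\smallskip
\noindent\textbf{Step 2: Estimates for one factor.}
We claim that
\begin{align}
 \|\omega_0*[\nu]_t-1\|_1&\lesssim\delta
   &&\text{for }t\in I\cup\{1\},\label{eq:a}\\
 \|\omega_1*[\nu]_t\|_1&\leq\tfrac12
   &&\text{for }t\in I,\label{eq:b}\\
 \bigl\|\,|\omega_1*[\nu]_1|-1\bigr\|_1&\lesssim\delta.\label{eq:c}
\end{align}
Fix $t\in I\cup\{1\}$, and take $k\geq0$ and $\beta$ from
Lemma~\ref{lem:dilates}.

\smallskip
\noindent\textit{The case $t\in I$ and $k\leq1$.}
Here $|1-kt|\geq1/(2T)$, so $\beta\leq e^{-T}$. For $|w|\leq\sqrt m$, the
Lipschitz bound on $\psi$ and \eqref{eq:psi} give
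$$
 P_\beta\psi(w)=\E\psi(\Gamma)+O(\delta^{-3}\sqrt m\,e^{-T})=1+O(\delta).
$$
By Lemma~\ref{lem:dilates}, $\|[\nu]_t-1\|_1\lesssim\delta$. Convolving
with $\omega_0$ and $\omega_1$ yields \eqref{eq:a} and \eqref{eq:b}.

\smallskip
\noindent\textit{The case $k\geq2$ or $t=1$.}
Define
$$
 A_0F(w):=\int_\TT F(e(-k\theta)w)\,d\theta,\qquad
 A_1F(w):=\int_\TT\chi(\theta)F(e(-k\theta)w)\,d\theta.
$$
These operators commute with $P_\beta$, do not increase Lipschitz
constants, and satisfy $\E|A_iF(\Gamma)|\leq\E|F(\Gamma)|$. Since
$G(k(z-\theta\mathbf v))=e(-k\theta)G(kz)$, Lemma~\ref{lem:dilates}
implies
\begin{equation}\label{eq:rotate}
 \int_{\TT^m}\bigl|\omega_i*[\nu]_t(z)-P_\beta A_i\psi(G(kz))\bigr|\,dz
 \lesssim\delta,\qquad i=0,1.
\end{equation}
Because $k\neq0$, the functions $e(kz_j)$ on $\TT^m$ are independent and
uniformly distributed on the unit circle. Lemma~\ref{lem:clt}, with
$w_0=b=0$ and $a=a_0=1$, shows that
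\begin{equation}\label{eq:haar}
 \int_{\TT^m}F(G(kz))\,dz=\E F(\Gamma)+O(\delta)
\end{equation}
for every $\delta^{-3}$-Lipschitz function $F$. Let $\Phi:\R\to\R$ be
$1$-Lipschitz. Using \eqref{eq:rotate}, then \eqref{eq:haar} with
$F=\Phi\circ P_\beta A_i\psi$, and then \eqref{eq:psi}, we get
\begin{equation}\label{eq:model}
 \int_{\TT^m}\Phi\bigl(\omega_i*[\nu]_t(z)\bigr)\,dz
 =\E\,\Phi\bigl(P_\beta A_i\psi_0(\Gamma)\bigr)+O(\delta).
\end{equation}

We have $A_0\psi_0(w)=1$ for all $w\neq0$. Hence \eqref{eq:model} with
$\Phi(u)=|u-1|$ gives \eqref{eq:a}.

Suppose that $k\geq2$. The function $\theta\mapsto\psi_0(e(-k\theta)w)$
has period $1/k$. In the integral defining $A_1\psi_0$ we may thus replace
$\chi(\theta)$ by
$$
 \frac1k\sum_{j=0}^{k-1}\chi\Bigl(\theta+\frac jk\Bigr).
$$
For almost every $\theta$, this average is zero if $k$ is even and has
absolute value $1/k$ if $k$ is odd. Therefore
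$|A_1\psi_0|\leq\frac13A_0\psi_0=\frac13$ away from the origin. Taking
$\Phi(u)=|u|$ in \eqref{eq:model} gives \eqref{eq:b}.

Suppose finally that $t=1$, so that $k=\beta=1$. For $\rho>0$, the number
$A_1\psi_0(\rho e(\phi))$ is the mean of $\chi$ over
$[\phi-\delta/2,\phi+\delta/2]$. It lies in $[-1,1]$, and it equals $\pm1$
unless $\phi$ is within $\delta/2$ of $\pm1/4$ modulo one. Taking
$\Phi(u)=\bigl||u|-1\bigr|$ gives \eqref{eq:c}.

\smallskip
\noindent\textbf{Step 3: Proof of \eqref{eq:on} and \eqref{eq:off}.}
Since $\chi(\theta+1/2)=-\chi(\theta)$, the function $\omega_1*[\nu]_1$
changes sign under translation by $\mathbf v/2$. The sets where it is
positive and negative thus have equal measure. Split its zero set into two
parts of equal measure. We obtain a function $s:\TT^m\to\{-1,1\}$ of mean
zero that agrees with the sign of $\omega_1*[\nu]_1$ off the zero set. By
\eqref{eq:c},
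$$
 \|\omega_1*[\nu]_1-s\|_1\lesssim\delta.
$$
Let $H:=\{s^{\otimes T}=1\}$. Then $|H|=1/2$ and
$1+s^{\otimes T}=2\cdot\one_H$. Now
$$
 \omega*[\nu^{\otimes T}]_t
 =(\omega_0*[\nu]_t)^{\otimes T}+(\omega_1*[\nu]_t)^{\otimes T}.
$$
By \eqref{eq:a} and \eqref{eq:tensor}, the first term is within
$O(T\delta)$ of $1$ in $L^1$. If $t=1$, the second term is within
$O(T\delta)$ of $s^{\otimes T}$. If $t\in I$, its norm is at most $2^{-T}$
by \eqref{eq:b}. Since $T\delta=T^{-4}$, both assertions follow.
\end{proof}

\subsection{The lower bound for finitely many radii}

Each averaging operator is a contraction on $L^1$, so
\begin{equation}\label{eq:trivial}
 \Theta(K,\cR)\leq\#\cR.
\end{equation}
The next proposition shows that this bound is almost attained in high
dimensions.

\begin{prop}\label{prop:finite}
Let $T$ be a sufficiently large integer and let $n\geq T^{299}$. Suppose
that $0<r_1<\cdots<r_N\leq Tr_1$ and that $r_{i+1}\geq(1+1/T)r_i$ for
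$1\leq i<N$. Then there is a symmetric convex body $K\subset\R^n$ such
that
\begin{equation}\label{eq:round}
 B\subseteq K\subseteq\Bigl(1+\frac{CT^{124}}n\Bigr)B
\end{equation}
and
\begin{equation}\label{eq:finite}
 \Theta(K,\{r_1,\ldots,r_N\})\geq(1-CT^{-1/2})N.
\end{equation}
\end{prop}

\begin{proof}
Since $1+(N-1)/T\leq(1+1/T)^{N-1}\leq T$, we have $N\leq T^2$. Also
$r_i/r_j\in I$ whenever $i\neq j$. We proceed in four steps.

\smallskip
\noindent\textbf{Step 1: Equal heights at all radii.}
Let $\nu_j$ be the image of $\nu$ under $x\mapsto x/r_j$, so that
$[\nu_j]_{r_i}=[\nu]_{r_i/r_j}$. Put $D:=NT^2m\leq T^{124}$, and define
$$
 \mu:=\bigotimes_{j=1}^N\bigl(\nu_j^{\otimes T}\bigr)^{\otimes T}
 \quad\text{on }\R^D,\qquad
 \Omega:=\bigotimes_{j=1}^N\omega^{\otimes T}\quad\text{on }\TT^D.
$$
The coordinates form $N$ groups, each consisting of $T$ copies of
$\TT^{mT}$. Let $E_i\subset\TT^D$ be the set of points whose $i$th group
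of coordinates lies in $H^T$. Then
\begin{equation}\label{eq:indep}
 |E_i|=2^{-T},\qquad|E_i\cap E_j|=2^{-2T}\quad(i\neq j).
\end{equation}
The function $\Omega*[\mu]_{r_i}$ is a tensor product of $NT\leq T^3$
factors. Estimate \eqref{eq:on} applies to the $T$ factors of the $i$th
group, and \eqref{eq:off} applies to all the others. By
\eqref{eq:tensor},
\begin{equation}\label{eq:height}
 \bigl\|\Omega*[\mu]_{r_i}-2^T\one_{E_i}\bigr\|_1\lesssim T^{-1},
 \qquad1\leq i\leq N.
\end{equation}
In particular, $\mu(\R^D)=1+O(T^{-1})$.

\smallskip
\noindent\textbf{Step 2: Construction of $K$.}
By \eqref{eq:nu} and Lemma~\ref{lem:convex}, we can write
$$
 d\mu=\delta^{-D/m}Ae^{-V(x)}\,dx,\qquad
 \tfrac12q\leq V\leq\tfrac12q+D.
$$
Here $V$ is even and convex, $q$ is a positive definite quadratic form,
and $Ae^{-q/2}$ is a probability density. Let $\ell:=n-D$, and define
$$
 K:=\{(x,y)\in\R^D\times\R^\ell:2V(x)+|y|^2\leq\ell\}.
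$$
This set is closed, convex and symmetric. If $\mathcal E$ denotes the
ellipsoid $\{q(x)+|y|^2\leq1\}$, then
$$
 \sqrt{\ell-2D}\,\mathcal E\subseteq K\subseteq\sqrt\ell\,\mathcal E.
$$
Thus $K$ is a symmetric convex body, and a linear image of it satisfies
\eqref{eq:round}. By linear invariance, it is enough to prove
\eqref{eq:finite} for $K$ itself.

Let $\widetilde\mu$ be the marginal on $\R^D$ of the uniform probability
measure on $K$. It is the normalization of the measure
$$
 d\mu^\circ:=\delta^{-D/m}A\Bigl(1-\frac{2V(x)}\ell\Bigr)_+^{\ell/2}\,dx.
$$
For $u\geq0$ and $h\geq1$ we have
$$
 0\leq e^{-u}-(1-u/h)_+^h\leq\frac{u^2}he^{-u}.
$$
The upper bound is clear when $u>h$. When $u\leq h$, it follows from
$e^u(1-u/h)^h\geq(1-u^2/h^2)^h\geq1-u^2/h$. Taking $h=\ell/2$, we obtain
\begin{equation}\label{eq:slice}
 \|\mu-\mu^\circ\|_1\leq\frac2\ell\int V^2\,d\mu.
\end{equation}
To bound the integral, note that
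$$
 \int e^{V/2}\,d\mu\leq\delta^{-D/m}A\int e^{-q/4}\,dx
 =\delta^{-D/m}2^{D/2}\leq e^D.
$$
Markov's inequality gives $\mu\{V>2D+2u\}\leq e^{-u}$ for $u\geq0$. As
$\mu(\R^D)\leq2$, it follows that $\int V^2\,d\mu\lesssim D^2$. The right
side of \eqref{eq:slice} is therefore $O(D^2/n)=O(T^{-1})$. Hence
$\mu^\circ$ has mass $1+O(T^{-1})$, and
\begin{equation}\label{eq:marginal}
 \|\widetilde\mu-\mu\|_1\lesssim T^{-1}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: Disjoint level sets.}
By \eqref{eq:marginal}, estimate \eqref{eq:height} holds with
$\widetilde\mu$ in place of $\mu$. Convolve $\Omega$ with a nonnegative
smooth approximate identity on $\TT^D$. Since there are only finitely many
radii, we obtain a smooth function $F\geq0$ with integral one such that
the functions $u_i:=F*[\widetilde\mu]_{r_i}$ satisfy
$$
 \|u_i-2^T\one_{E_i}\|_1\lesssim T^{-1},\qquad1\leq i\leq N.
$$
Put $\lambda:=(1-T^{-1/2})2^T$. By Chebyshev's inequality,
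$$
 |E_i\cap\{u_i\leq\lambda\}|\lesssim T^{-1/2}2^{-T}.
$$
The sets
$$
 E_i':=\bigl(E_i\cap\{u_i>\lambda\}\bigr)\setminus\bigcup_{j\neq i}E_j
$$
are pairwise disjoint. By \eqref{eq:indep} and $N2^{-T}\leq T^{-1}$, each
has measure at least $(1-CT^{-1/2})2^{-T}$. Their union $E$ therefore
satisfies
\begin{equation}\label{eq:level}
 \max_{1\leq i\leq N}u_i>\lambda\ \text{ on }E,\qquad
 \lambda|E|\geq(1-CT^{-1/2})N.
\end{equation}

\smallskip
\noindent\textbf{Step 4: Proof of \eqref{eq:finite}.}
Regard $F$ and $u_i$ as periodic functions on $\R^D$. Choose an integer
$R_0$ with $r_NK\subseteq[-R_0,R_0]^n$. For an integer $R>R_0$, let
$$
 f_R(x,y):=F(x)\one_{[-R,R]^n}(x,y),
$$
so that $\|f_R\|_{L^1(\R^n)}=(2R)^n$. If $(x,y)\in[-R+R_0,R-R_0]^n$, then
$$
 \frac1{|K|}\int_Kf_R(x-r_ix',y-r_iy')\,dx'\,dy'
 =\int_{\R^D}F(x-r_ix')\,d\widetilde\mu(x')=u_i(x).
$$
By \eqref{eq:level}, the maximal function of $f_R$ exceeds $\lambda$ on a
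set of measure at least $(2R-2R_0)^n|E|$. Hence
$$
 \Theta(K,\{r_1,\ldots,r_N\})\geq(1-R_0/R)^n\lambda|E|.
$$
Letting $R\to\infty$ proves \eqref{eq:finite}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for general sets of radii}

We begin with the upper bound. We use the localization theorem of Naor and
Tao \cite[Theorem~1.1]{NT} in the following form. Suppose that, in a
metric measure space, multiplying the radius of a ball by $1+1/n$
multiplies its measure by at most $5$. Then the centered maximal operators
satisfy
$$
 \|M_{\cR}\|_{L^1\to L^{1,\infty}}
 \lesssim1+\sup_{r>0}\|M_{\cR\cap[r,nr]}\|_{L^1\to L^{1,\infty}}.
$$
The hypothesis holds for Lebesgue measure and any norm on $\R^n$, because
$(1+1/n)^n<e$. Together with \eqref{eq:trivial}, this gives
$\Theta_n(\cR)\lesssim N_n(\cR)$.

For the lower bound, first let $n$ exceed a large absolute constant, and
put $T:=\lceil n^{1/300}\rceil$. Then $T^{299}\leq n\leq T^{300}$. By
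\eqref{eq:sep}, the number $N_n(\cR)$ is finite, and $r'/r\geq1+1/T$ for
$r<r'$ in $\cR$. Every interval $[r,nr]$ is covered by $300$ intervals of
the form $[\rho,T\rho]$. We can therefore find $r_1<\cdots<r_N$ in $\cR$
with $r_N\leq Tr_1$ and $N\geq N_n(\cR)/300$. The body given by
Proposition~\ref{prop:finite} satisfies
$$
 \Theta(K,\cR)\geq\Theta(K,\{r_1,\ldots,r_N\})
 \geq\frac N2\geq\frac{N_n(\cR)}{600}.
$$
It lies between $B$ and $(1+n^{-1/2})B$, since
$CT^{124}\leq Cn^{124/299}\leq n^{1/2}$.

In the finitely many remaining dimensions, \eqref{eq:sep} bounds
$N_n(\cR)$ by an absolute constant. Testing on indicators of large balls
gives $\Theta(B,\cR)\geq1$, so we may take $K=B$.

Finally, $2^{\Z}$ satisfies \eqref{eq:sep} for every $n$, and
$N_n(2^{\Z})=1+\lfloor\log_2n\rfloor$. This establishes
Theorem~\ref{thm:main}. \qed

\begin{rem}\label{rem:final}
Any fixed nonempty finite set $\cR$ satisfies the hypotheses of
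Proposition~\ref{prop:finite} for all large $T$. In view of
\eqref{eq:trivial}, this shows that
$$
 \lim_{n\to\infty}\Theta_n(\cR)=\#\cR.
$$
Applying this to finite subsets, we see that a set of radii admits a weak
type $(1,1)$ bound independent of the body and the dimension if and only
if it is finite.

The bodies can also be brought closer to the ball. Fix $0<\varepsilon<1$,
and apply Proposition~\ref{prop:finite} with
$T=\lfloor n^{\varepsilon/300}\rfloor$ to the powers of two in $[1,T]$.
For $n$ large in terms of $\varepsilon$, we obtain a body with
$$
 B\subseteq K\subseteq(1+n^{-1+\varepsilon})B,\qquad
 \Theta(K,2^{\Z})\gtrsim\varepsilon\log n.
$$
By contrast, if $B\subseteq K\subseteq(1+a/n)B$, then a pointwise
comparison of the averages gives $\Theta(K,\cR)\leq e^a\Theta(B,\cR)$ for
every $\cR$.
\end{rem}

\end{document}
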